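\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bFp}{\bar{\mathbb{F}}_p}
\newcommand{\bZp}{\bar{\mathbb{Z}}_p}
\newcommand{\bQp}{\bar{\mathbb{Q}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sU}{\mathsf{U}}
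\newcommand{\wT}{\widetilde{T}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Avg}{\mathbb{E}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Lifts of small or prescribed Hodge type]
{Lifts of small or prescribed Hodge type for mod $p$ Langlands parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a $p$-adic field $F$ and a reductive group $G$, not necessarily
connected. We prove that every $\Gal_F\to G(\bFp)$ has a potentially
crystalline lift of any prescribed regular Hodge type.

If $G$ is connected, or is an arbitrary $L$-group, there is also a
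regular lift that is crystalline over the splitting field and whose
Hodge--Tate gaps are explicitly bounded. When $G^\circ$ has connected
center, the gaps lie in the range of Serre weights. Nothing is assumed
about $p$ or $F$, and wild ramification is allowed.

The main input is a count of mod $p$ parameters by the character theory
of finite groups. It determines the dimension of all parabolic
Emerton--Gee stacks.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be any prime and let $F$ be an extension of $\Q_p$ of finite
degree $d$. We work over the ring of integers $\cO$ of a $p$-adic field,
with uniformizer $\varpi$ and residue field $\F$, and we enlarge $\cO$
whenever convenient. Let $G$ be a smooth affine group scheme over $\cO$
such that $G^\circ$ is split reductive and $G/G^\circ=\Gal(E/F)$ for a
finite Galois extension $E/F$. A \emph{parameter} is a continuous
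homomorphism $\Gal_F\to G(A)$ lifting the projection to $\Gal(E/F)$.
The case $E=F$ is that of connected groups. A mod $p$ representation
valued in any disconnected reductive group becomes a parameter once we
discard the components that it does not meet.

Fix a Borel pair $(B^\circ,T)$ of $G^\circ$, with positive roots $\Phi^+$
and simple roots $\Delta$. The group $\Gal(E/F)$ acts on $T$ and permutes
$\Delta$. A \emph{Hodge type} is a family $\mu=(\mu_\kappa)$ of dominant
cocharacters, indexed by the embeddings $\kappa:E\to\bQp$, such that
$\mu_{\kappa\sigma^{-1}}=\sigma\mu_\kappa$ for $\sigma\in\Gal(E/F)$. It is
\emph{regular} if $\langle\alpha,\mu_\kappa\rangle\ge1$ for all
$\alpha\in\Delta$ and all $\kappa$. The Hodge type of a de Rham parameter
consists of the Hodge--Tate cocharacters of its restriction to $\Gal_E$.
The cyclotomic character $\epsilon$ has weight $1$.

Some statements use the following condition, which holds for connected
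groups and for all $L$-groups:
\begin{quotation}
(S) Either $E/F$ is unramified, or $G=G^\circ\rtimes\Gal(E/F)$ for an
action preserving $(B^\circ,T)$.
\end{quotation}
Let $z$ be the exponent of the cokernel of
$X_*(T)\to X_*(T_{\mathrm{ad}})$, so that $z=1$ when the center of
$G^\circ$ is a torus. Choose a set $J$ of embeddings $F\to\bQp$
containing exactly one above each embedding of the residue field.

\begin{thm}[Theorem \ref{thm:small}]\label{thm:A}
Assume {\rm(S)}. Every parameter $\Gal_F\to G(\bFp)$ has a lift to
$G(\bZp)$ which is crystalline over $E$ and whose Hodge type satisfies
\begin{equation}\label{eq:range}
1\le\langle\alpha,\mu_\kappa\rangle\le
\begin{cases} zp & \kappa|_F\in J,\\ z & \kappa|_F\notin J\end{cases}
\qquad(\alpha\in\Delta).
\end{equation}
\end{thm}

Crystalline representations with finite image are unramified. So, for
arbitrary $G$, a mod $p$ parameter has a crystalline lift if and only if
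$E/F$ is unramified. For $z=1$, the range \eqref{eq:range} is that of the
Hodge types attached to Serre weights (cf.\ \cite{GHS18}).

If we allow ramification, the Hodge type can be chosen freely. Write
$q_E$ for the size of the residue field of $E$, and let $E_1$ be the tame
extension of $E$ generated by a $(q_E-1)$-th root of a uniformizer.

\begin{thm}[Theorem \ref{thm:prescribed}, Corollary \ref{cor:final}]
\label{thm:B}
There is a finite extension $L/E$, depending only on $G$ and $E/F$, such
that the following hold for every regular Hodge type $\mu$ and every
parameter $\bar\rho:\Gal_F\to G(\bFp)$.
\begin{enumerate}
\item $\bar\rho$ has a lift of Hodge type $\mu$ that is crystalline over
$L$.
\item Under {\rm(S)}, $\bar\rho$ has a lift of Hodge type $\mu$ that is
semistable over $E_1$. It can be taken crystalline over $E_1$ if for each
$\alpha\in\Delta$ some $\langle\alpha,\mu_\kappa\rangle$ is at least $2$.
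\end{enumerate}
If $\mu$ is not regular, no finite extension $L$ makes {\rm(1)} true for
all $\bar\rho$.
\end{thm}

Along the way we obtain the following geometric result. The standard
parabolics $P$ and their Emerton--Gee stacks $\cX_P$ are defined in
Notation \ref{not:main} and Section \ref{sec:stacks}. They include $G$
and $B=N_G(B^\circ)$.

\begin{thm}[Section \ref{sec:lifts}]\label{thm:C}
For every standard parabolic $P$, the stack $\cX_{P,\red}$ is
equidimensional of dimension $d\,\#\Phi^+$, and the Borel-valued points
are dense in it. If $\bar\rho$ takes values in $B$, the lifts in Theorems
\ref{thm:A} and \ref{thm:B} can be chosen with values in $B$.
\end{thm}

\begin{remark}
The bound $p$ in \eqref{eq:range} is optimal already for $\GL_2$ over
$\Q_p$ with $p$ odd: a tr\`es ramifi\'ee extension has no crystalline
lift whose weights differ by one of $1,\dots,p-1$ \cite{GLS14}.

Condition (S) cannot simply be dropped from Theorem \ref{thm:A}. Take
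$G=N_{\SL_2}(T)$ and $E/F$ ramified quadratic. Mod $p$ parameters exist
by Lemma \ref{lem:torus}. The inertial type of a lift crystalline over
$E$ would be an involution in $G(\bQp)\smallsetminus T(\bQp)$, and there
is none.
\end{remark}

\subsection{Past works}

\subsubsection{}
For $\GL_n$, crystalline lifts with small regular weights were
constructed by Emerton and Gee \cite[Theorem 6.4.4]{EG23}. For other
groups, Lin lifted irreducible representations \cite{Lin22} and elliptic
parameters of tame groups \cite{Lin23a}, and treated classical groups in
\cite{Lin23b}. Aoki \cite{Ao25} lifted semisimple representations with
fixed abelianization. Pa\v{s}k\=unas and Quast \cite{PQ24} proved that
every mod $p$ parameter lifts to characteristic $0$, with no
Hodge-theoretic condition on the lift.

\subsubsection{}
The closest work is \cite{Lin26}. There $G$ is connected with connected
center and $p$ exceeds the Coxeter number. Crystalline lifts, of
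unspecified Hodge type, are obtained when $G=\mathrm F_4$ or
$d>\frac12\dim G$. That paper also produces tamely potentially
semistable lifts of certain particular Hodge types, and it shows that
$\cX_{B,\red}$ is equidimensional provided its dimension is at most
$d\,\#\Phi^+$. Our theorems remove these hypotheses, control the Hodge
type, and cover disconnected groups.

It is suggested in \cite[\S1.1]{Lin26} that generic points of four
components of $\cX_{B,\red}$ for $\mathrm F_4$ over $\Q_p$ have no
Borel-valued lift. By Theorem \ref{thm:C} they do have one.

\subsection{The strategy}

\subsubsection{Dimension bounds give lifts}
Obstruction theory bounds the dimension of a parabolic deformation ring
from below. A matching upper bound on its special fiber forces it to have
a point in characteristic $0$; this is how flatness is proved in
\cite{BIP23,PQ24}. In this way we lift all Borel-valued parameters. As in
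\cite{EG23,Lin26}, having a lift of a given type is a closed condition on
the Emerton--Gee stack. It remains to see that Borel-valued points are
dense, which is again a dimension estimate.

\subsubsection{Counting gives dimension bounds}
We do not write down equations for the stacks. We count their
$\F_q$-points, by a method familiar for representation varieties of
Fuchsian groups \cite{LS05}. A Frobenius-type inequality reduces the
count to a sum of $\chi(1)^{-d}$ over orbits of characters $\chi$ of a
unipotent radical $U$. This radical can have very many conjugacy classes.
We compare them with the boundedly many unipotent classes of the ambient
reductive group, using a partition of unity on the conjugates of $P$.

This suffices for $d\ge2$. For $F=\Q_p$ we use in addition that
$\epsilon$ takes the value $-1$. The relevant characters are then real up
to an automorphism, and a twisted Frobenius--Schur indicator saves the
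missing factor of $\chi(1)$.

\subsection{Final thoughts}
We do not determine all Hodge types of crystalline lifts of a given
$\bar\rho$, and we do not label the components of $\cX_{G,\red}$. No
machine computation is used. The paper has three parts.
\begin{itemize}
\item {\bf Part I} counts parameters over finite fields.
\item {\bf Part II} applies the count to stacks and deformation rings.
\item {\bf Part III} constructs the lifts.
\end{itemize}

\begin{notation}\label{not:main}
Put $\nu=\#\Phi^+$. Write $I_F\supset I_F^+$ for the inertia and wild
inertia groups. A $\Gal(E/F)$-stable subset of $\Delta$ defines a
parabolic $P^\circ\supset B^\circ$ with Levi $M^\circ\supset T$ and
unipotent radical $U$. We call $P=N_G(P^\circ)=U\rtimes M$ a
\emph{standard parabolic}, where $M=N_P(M^\circ)$. The group $M$ satisfies
the same hypotheses as $G$. If $\ell$ is its number of positive roots,
then $\dim U=\nu-\ell$. The Levi of $B$ is denoted by $\wT$. A parameter
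in $P$ is \emph{Borel-valued} if it is $P^\circ$-conjugate to one with
values in $B$. Dimensions of group schemes are relative to $\cO$.
\end{notation}

\part*{Part I: Counting mod $p$ parameters}

\section{A non-abelian local Euler characteristic}

Identify $\mu_{p^\infty}(\bar F)$ with a subgroup of $\mathbb C^\times$,
and abbreviate $H^i(\Gal_F,-)$ to $H^i(-)$. Let
\[
1\to U\to\cE\to\Gal_F\to1
\]
be an extension of profinite groups in which $U$ is a finite $p$-group.
The group $\cE$ acts on the complex characters of $U$, and of any normal
subgroup of $\cE$ contained in $U$, by
\[
(x\chi)(u)=\chi(x^{-1}u^{\epsilon(x)}x).
\]
In this section ``fixed'' refers to this action, and sections are
continuous homomorphisms. For a direct product $\cE$, an exact form of
the next result is due to Yamagishi \cite{Ya95}; see also \cite{BBG25}.

\begin{thm}\label{thm:frob}
The number of sections of $\cE\to\Gal_F$ is at most
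\[
|U|^{d+1}\sum_{\chi\in\Irr(U)\ \mathrm{fixed}}\chi(1)^{-d}.
\]
\end{thm}

\begin{proof}
Let $A\subset U$ be normal in $\cE$ and let $\psi:A\to\mu_{p^\infty}$ be
a fixed homomorphism. A section $s$ of $\cE/A$ pulls $\cE$ back to an
extension of $\Gal_F$ by $A$. Its pushout along $\psi$ has a class
$t\in H^2(\mu_{p^\infty})=\Q_p/\Z_p$. Put $e_\psi(s)=\exp(2\pi it)$ and
\[
Z(\cE,A,\psi)=\frac1{[U:A]}\sum_s e_\psi(s).
\]
The theorem is the case $A=1$ of the inequality
\begin{equation}\label{eq:twisted}
|Z(\cE,A,\psi)|\le\sum_\chi\Bigl(\frac{[U:A]}{\chi(1)}\Bigr)^d,
\end{equation}
where $\chi$ runs over the fixed irreducible characters of $U$ above
$\psi$.

We prove \eqref{eq:twisted} by induction on $[U:A]$. Both sides equal $1$
if $A=U$. Otherwise divide by $\ker\psi$, so that $A$ is cyclic and
central in $U$. Choose a minimal normal subgroup $V=A'/A$ of $\cE/A$
inside $U/A$. It is central in $U/A$ and is a simple
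$\F_p[\Gal_F]$-module. Hence the center of $A'$ is $A'$ or $A$.

\emph{Case 1: $A'$ is abelian.}
Fix a section $\bar s$ of $\cE/A'$. It makes $A'$ a Galois module and has
an obstruction class $o\in H^2(A')$. Let $j:H^2(A)\to H^2(A')$ be the
natural map. Sections $s$ of $\cE/A$ above $\bar s$ exist exactly when
$o$ is in the image of $j$. They then form a torsor under $Z^1(V)$, and
their obstruction classes run through $j^{-1}(o)$, each
$|Z^1(V)|/|\ker j|$ times. By local duality, the characters of $H^2(A')$
are given by the equivariant maps $A'\to\mu_{p^\infty}$, and likewise for
$A$. Fourier inversion gives
\[
\sum_{s\mapsto\bar s}e_\psi(s)
=\frac{|Z^1(V)|\,|H^2(A)|}{|\ker j|\,|H^2(A')|}
\sum_{\psi'}e_{\psi'}(\bar s),
\]
where $\psi'$ runs over the extensions of $\psi$ to $A'$ fixed by
$\bar s$. The cokernel of $j$ is $H^2(V)$. So the factor in front is
$|Z^1(V)|/|H^2(V)|=|V|^{d+1}$, by the Euler characteristic formula.
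Summing over $\bar s$, we get
\[
Z(\cE,A,\psi)=|V|^d\sum_{\psi'}Z(\cE_{\psi'},A',\psi').
\]
Now $\psi'$ runs over representatives of the $U$-orbits of those
extensions whose stabilizer $\cE_{\psi'}$ surjects onto $\Gal_F$. Put
$U_{\psi'}=U\cap\cE_{\psi'}$. By Clifford theory, induction takes the
fixed irreducible characters $\chi'$ of the groups $U_{\psi'}$ above
$\psi'$ to distinct fixed irreducible characters $\chi$ of $U$. Since
$|V|[U_{\psi'}:A']/\chi'(1)=[U:A]/\chi(1)$, the induction hypothesis
gives \eqref{eq:twisted}.

\emph{Case 2: $A'$ has center $A$.}
The commutator is a perfect equivariant pairing $V\times V\to\mu_p$. For
$C=C_U(A')$ we therefore have $U=A'C$ and $A'\cap C=A$. We may assume
that $\cE/A$ has a section $s_0$, through which $\Gal_F$ acts on $U$. Let
$\cE_C$ be the preimage of $(C/A)s_0(\Gal_F)$.

The sections of $\cE/A$ are the products $cs$, with $c\in Z^1(V)$ and $s$
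a section of $\cE_C/A$. As $A'$ and $C$ commute,
$e_\psi(cs)=f(c)e_\psi(s)$. Here $f(c)$ is the root of unity attached to
the $2$-cocycle $\tilde c(g)\cdot{}^g\tilde c(h)\cdot\tilde c(gh)^{-1}$,
for a cochain $\tilde c$ lifting $c$ to $A'$. This formula shows that
$f(cc')/f(c)f(c')$ is the Tate pairing of $c'$ and $c$, whose radical in
$Z^1(V)$ is $B^1(V)$. Since $|H^2(V)|=|H^0(V)|$, we obtain
\[
\Bigl|\sum_c f(c)\Bigr|^2\le|Z^1(V)|\,|B^1(V)|=|V|^{d+2}.
\]
Thus $|Z(\cE,A,\psi)|\le|V|^{d/2}|Z(\cE_C,A,\psi)|$.

The group $A'$ has a unique irreducible character $\vartheta$ above
$\psi$. It is fixed and has degree $|V|^{1/2}$. The map
$\chi'\mapsto\vartheta\otimes\chi'$ embeds the $\cE_C$-fixed irreducible
characters of $C$ above $\psi$ into the fixed irreducible characters of
$U$. The induction hypothesis again gives \eqref{eq:twisted}.
\end{proof}

\section{Characters of unipotent radicals}

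Let $\F_q$ run through the finite extensions of $\F$. We write $X\ll Y$
if $X\le cY$ for a constant $c$ depending only on $G$ and $E/F$. The
symbol $\Avg$ denotes an average over a finite set.

Let $P=U\rtimes M$ be a standard parabolic. Write $\sG,\sP,\sM,\sU$ for
the groups of $\F_q$-points of $G^\circ,P^\circ,M^\circ,U$. In this
section $M(\F_q)$ acts on $\Irr(\sU)$ by ordinary conjugation.

\begin{thm}\label{thm:zeta}
{\rm(1)} We have $\sum_{\chi\in\Irr(\sU)/\sM}\chi(1)^{-2}\ll1$.

{\rm(2)} Let $g\in M(\F_q)$. Then $\sum\chi(1)^{-1}\ll\log q$, where the
sum is over the $\sM$-orbits that $g$ carries to their complex
conjugates.
\end{thm}

For $x\in P(\F_q)$, let $a(x)$ be the number of parabolic
$\F_q$-subgroups of $G^\circ$ normalized by $x$. Let $b(x)\ge1$ be the
number of these contained in $P^\circ$. Set
\[
w(x)=\frac{b(x)}{a(x)},\qquad
n^\pm(x)=\#\{u\in\sU: xux^{-1}=u^{\pm1}\}.
\]

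\begin{lem}\label{lem:weight}
There is a constant $K$, independent of $q$, such that for all
$g\in M(\F_q)$,
\[
\Avg_{x\in g\sU}\,w(x)^{-1}\le K,\qquad
\Avg_{x\in g\sP}\,w(x)n^\pm(x)\le K.
\]
\end{lem}

\begin{proof}
A parabolic contained in $P^\circ$ contains $U$, so $b$ is constant on
$g\sU$. By Burnside's lemma for a coset, $\Avg_{x\in g\sU}a(x)$ is the
number of $g$-stable $\sU$-orbits of parabolic $\F_q$-subgroups $Q$. Such
an orbit determines the parabolic $Q'=(Q\cap P^\circ)U\subset P^\circ$,
which is normalized by $g$.

Suppose that $Q$ and $hQh^{-1}$, with $h\in\sP$, give the same $Q'$. Then
$h\in Q'(\F_q)$. This group equals $\sU\cdot(Q\cap P^\circ)(\F_q)$,
because $Q\cap U$ is connected. So the $\sU$-orbit of $Q$ is determined
by $Q'$ and the $\sP$-orbit of $Q$. The number of $\sP$-orbits is bounded
by the Bruhat decomposition. This proves the first inequality.

For the second, conjugation gives
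\[
|\sG|\cdot\Avg_{x\in g\sP}\,w(x)n^\pm(x)
=\sum_{h\in\sG/\sP}\ \sum_{(x,u)}w(h^{-1}xh),
\]
where $x\in hg\sP h^{-1}$, $u\in h\sU h^{-1}$ and $xux^{-1}=u^{\pm1}$. A
parabolic lies in at most one conjugate of $P^\circ$. Hence, for a given
$x$, the weights $w(h^{-1}xh)$ add up to at most $1$. The right side is
therefore at most the number of pairs $(x,u)\in g\sG\times\sG$ with $u$
unipotent and $xux^{-1}=u^{\pm1}$. Each $u$ occurs in at most
$|C_\sG(u)|$ pairs, so this number is at most $|\sG|$ times the number of
unipotent classes of $\sG$. The latter is bounded independently of $q$,
by the finiteness of the number of geometric unipotent classes
\cite{Lu76} and Lang's theorem.
\end{proof}

If $y\in M(\F_q)$ fixes $\chi\in\Irr(\sU)$, choose an extension
$\tilde\chi$ of $\chi$ to $\langle\sU,y\rangle$. By Schur orthogonality,
the functions $\tilde\chi$ are orthonormal on the coset $y\sU$.
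Computing the trace of conjugation by $x\in y\sU$ on $\mathbb C[\sU]$ in
two ways gives $\sum_\chi|\tilde\chi(x)|^2=n^+(x)$.

\begin{proof}[Proof of Theorem \ref{thm:zeta}]
(1) Let $y\in\sM$ fix $\chi$. With averages over $y\sU$, the
Cauchy--Schwarz inequality and Lemma \ref{lem:weight} give
\[
1=(\Avg|\tilde\chi|^2)^2
\le\Avg(w^{-1}|\tilde\chi|^2)\,\Avg(w|\tilde\chi|^2)
\le K\chi(1)^2\,\Avg(w|\tilde\chi|^2).
\]
Hence $\sum_{y\chi=\chi}\chi(1)^{-2}\le K\,\Avg_{x\in y\sU}w(x)n^+(x)$.
Average over $y\in\sM$. The left side becomes the sum over orbits, and
the right side is at most $K^2$.

(2) Let $y\in g\sM$ carry $\chi$ to $\bar\chi$. Then $y^2$ fixes $\chi$.
Let $\pi$ be a unitary representation of $\langle\sU,y^2\rangle$ whose
character $\tilde\chi$ extends $\chi$. We need a variant of the twisted
Frobenius--Schur indicator of \cite{KM90}:
\begin{equation}\label{eq:FS}
\bigl|\Avg_{x\in y\sU}\,\tilde\chi(x^2)\bigr|=1.
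\end{equation}
To see this, put $\Pi(u)=\pi(u)\otimes\pi(yuy^{-1})$ and
$S(v\otimes v')=v'\otimes\pi(y^2)v$. Then
$\tilde\chi((uy)^2)=\tr(\Pi(u)S)$ and $S\Pi(u)S^{-1}=\Pi(yuy^{-1})$. The
$\sU$-invariants of $\Pi$ form a line, which the unitary operator $S$
preserves. The average in \eqref{eq:FS} is the eigenvalue of $S$ on this
line.

Fix $D\ge1$, and let $X_y$ be the set of $\chi$ of degree $D$ that $y$
carries to $\bar\chi$. Put $\Omega=\{x\in y\sU: w(x)\ge1/(2KD)\}$. By
Lemma \ref{lem:weight}, the complement of $\Omega$ has density at most
$1/(2D)$ in $y\sU$. For $v\in y^2\sU$ put $f(v)=\#\{x\in\Omega:x^2=v\}$.
As $|\tilde\chi|\le D$, \eqref{eq:FS} gives
$|\Avg_{y^2\sU}f\tilde\chi|\ge\frac12$ for all $\chi\in X_y$.

Note that $(xu)^2=x^2$ if and only if $xux^{-1}=u^{-1}$. Bessel's
inequality therefore yields
\[
\frac{|X_y|}4\le\Avg_{y^2\sU}f^2
\le\frac1{|\sU|}\sum_{x\in\Omega}n^-(x)
\le2KD\,\Avg_{x\in y\sU}w(x)n^-(x).
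\]
The average of $|X_y|$ over $y\in g\sM$ is the number of orbits of degree
$D$ occurring in (2). So there are at most $8K^2D$ of them. Finally, $D$
is a power of $p$ not exceeding $q^\nu$, which leaves $O(\log q)$
possibilities.
\end{proof}

\section{The number of parabolic parameters}

\begin{lem}\label{lem:classes}
Fix $n$ and an integer $e$ prime to $p$. In a finite subgroup of
$\GL_n(\bFp)$, the number of conjugacy classes of elements with $x^e=1$
is bounded in terms of $n$ and $e$.
\end{lem}

\begin{proof}
Suppose first that $e$ is a power of a prime $l$. By Sylow's theorem we
may assume that the group is an $l$-group. It is then monomial, so it has
a normal abelian subgroup $A$ of index at most $n!$ generated by $n$
elements. If $x^e=1$, the $A$-classes of solutions in $Ax$ are
parametrized by $H^1(\Z/e,A)$. This is a subquotient of $A$ killed by
$e$, so its order is at most $e^n$.

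In general, choose the $l$-part of $x$ up to conjugacy, and apply
induction on $e$ to its centralizer.
\end{proof}

A parameter $r$ with values in $M(\F_q)$ or $M(\bFp)$ is
\emph{irreducible} if it normalizes no proper parabolic of $M^\circ$
defined over the field in question. We use three facts about a finite
$p$-subgroup $Q\subset M(\F_q)$.

\begin{itemize}
\item[(a)] If $Q$ acts on a connected reductive $\F_q$-group, it
normalizes a Borel $\F_q$-subgroup, since the number of these is prime to
$p$.
\item[(b)] If $Q$ acts on a non-trivial connected unipotent group, it has
infinitely many fixed $\bFp$-points. Indeed, it acts on an infinite
characteristic subgroup $V$ which is an $\F_p$-vector space, and
$\dim V\le|Q|\dim V^Q$.
\item[(c)] If $Q$ is normalized by an irreducible parameter and
normalizes a Borel subgroup of $M^\circ$, then over $\bFp$ it normalizes
a maximal torus of that Borel subgroup.
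\end{itemize}
Fact (c) follows from Kempf's theory in the form of
\cite[Theorem 5.16, Definition 5.17]{BMRT13}. To a subgroup $Q$ of a
possibly disconnected reductive group $M$ that is not completely
reducible, it attaches a canonical proper parabolic of $M^\circ$. This
parabolic is normalized by $N_M(Q)$, and it is defined over the perfect
ground field if $Q$ is.

\begin{lem}\label{lem:levi}
Let $H\subset\sM$ be a subgroup normalized by a parameter
$r_0:\Gal_F\to M(\F_q)$. Let $\cR$ be the set of irreducible parameters
$r$ with $r(\gamma)\in Hr_0(\gamma)$ for all $\gamma$. Then
\[
|\cR|\ll|H|\,q^{\max(\ell-1,0)}.
\]
\end{lem}

\begin{proof}
Given $r|_{I_F}$, there are at most $|C_H(r(I_F))|$ choices for the image
of a Frobenius element. So $|\cR|/|H|$ is at most the number of
$H$-conjugacy classes of restrictions $r|_{I_F}$.

\emph{Wild inertia.}
Let $\Sigma$ be a Sylow $p$-subgroup of $Hr_0(I_F^+)$. This group equals
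$H\Sigma$, so after conjugating by $H$ we may assume
$r(I_F^+)\subset\Sigma$. By (a), $\Sigma$ normalizes a Borel
$\F_q$-subgroup $N'T'$ of $M^\circ$. Its normalizer in $M$ has the form
$N'\rtimes\wT'$, where $\wT'$ has identity component $T'$.

Since $T'(\bFp)$ has no $p$-torsion, the image of $\Sigma$ in $\wT'$
embeds in $\Gal(E/F)$. So all our restrictions $r|_{I_F^+}$ have the same
projection $s:I_F^+\to\wT'(\F_q)$. By (c), each of them is
$N'(\bFp)$-conjugate to $s$. The $N'$-orbit of $s$ is an affine space
over $\F_q$, and by (b) its dimension is at most $\max(\ell-1,0)$. Thus
there are at most $q^{\max(\ell-1,0)}$ classes of restrictions to
$I_F^+$. We also see that every $r\in\cR$ is trivial on $I_E^+$.

\emph{Tame inertia.}
Embed $M$ in $\GL_n$. The group $r(I_E)$ is cyclic of order prime to $p$,
and a generator is conjugate to its $q_E$-th power. So its order divides
$q_E^{n!}-1$. Let $\tau$ topologically generate a complement to $I_F^+$
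in $I_F$. Then $r(\tau)^e=1$ for an integer $e$ prime to $p$ that depends
only on $G$ and $E/F$.

Fix $r|_{I_F^+}$ and put $H'=C_H(r(I_F^+))$. The possible values of
$r(\tau)$ normalize $H'$ and lie in a single coset of it. This coset
generates a group in which $H'$ has index at most $e$. By Lemma
\ref{lem:classes}, the values fall into boundedly many $H'$-classes.
\end{proof}

\begin{thm}\label{thm:count}
The number of parameters $\Gal_F\to P(\F_q)$ is
$\ll|\sP|\,q^{d\nu}\log q$. The number of those that are not Borel-valued
is $\ll|\sP|\,q^{d\nu-1}\log q$.
\end{thm}

\begin{proof}
Let $n(P)$ be the number of parameters in $P(\F_q)$ whose projection $r$
to $M(\F_q)$ is irreducible. For $\chi\in\Irr(\sU)$, let $\cR_\chi$ be
the set of irreducible $r$ such that
\[
\chi(r(\gamma)ur(\gamma)^{-1})=\chi(u^{\epsilon(\gamma)})
\qquad(\gamma\in\Gal_F,\ u\in\sU).
\]
Applying Theorem \ref{thm:frob} to each $\sU\rtimes_r\Gal_F$, we get
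\[
\frac{n(P)}{|\sP|}\le|\sU|^d\sum_{\chi\in\Irr(\sU)/\sM}
\frac{|\cR_\chi|}{|\sM_\chi|}\,\chi(1)^{-d},
\]
where $\sM_\chi$ is the stabilizer of $\chi$. Galois conjugate characters
have the same stabilizer. So the members of $\cR_\chi$ normalize
$\sM_\chi$ and are congruent to one another modulo $\sM_\chi$. Hence
Lemma \ref{lem:levi} applies with $H=\sM_\chi$.

If $d\ge2$, we bound the remaining sum by Theorem \ref{thm:zeta}(1). If
$d=1$, choose $\gamma$ with $\epsilon(\gamma)=-1$ and $g\in M(\F_q)$
above $\gamma|_E$. When $\cR_\chi$ is non-empty, $g$ carries the orbit of
$\chi$ to its complex conjugate, so Theorem \ref{thm:zeta}(2) applies. In
both cases
\[
\frac{n(P)}{|\sP|}\ll q^{d(\nu-\ell)+\max(\ell-1,0)}\log q.
\]
The exponent is $d\nu$ for $P=B$, and at most $d\nu-1$ otherwise.

Finally, take a minimal parabolic $\F_q$-subgroup of $P^\circ$ normalized
by a given parameter in $P(\F_q)$. This shows that the parameter is
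$\sP$-conjugate to one counted by $n(P')$, for a standard parabolic
$P'\subset P$. At most $[\sP:\sP']\,n(P')$ parameters arise from a given
$P'$. Summing over $P'$ proves both bounds.
\end{proof}

\begin{example}[$\PGL_2$]
Let $q_F$ be the size of the residue field of $F$, and suppose that
$q_F-1$ divides $q-1$. There are $(q_F-1)(q-1)$ characters
$\Gal_F\to\F_q^\times$. Each has $q^{d+1}$ cocycles, except for the
cyclotomic character, which has $q^{d+2}$. So the Borel subgroup of
$\PGL_2$ receives exactly $|B(\F_q)|\,q_F\,q^d$ parameters. The
coefficient $q_F$ is the number of Serre weights of $\SL_2$.
\end{example}

\part*{Part II: The parabolic Emerton--Gee stacks}

\section{Representability and dimension}\label{sec:stacks}

Let $\cX_n$ be the stack of rank $n$ projective \'etale
$(\varphi,\Gamma)$-modules for $F$. We use the following results of
\cite{EG23}.
\begin{itemize}
\item[(EG1)] $\cX_n$ is a Noetherian formal algebraic stack, and
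$\cX_{n,\red}$ is of finite type over $\F$ (Theorem 1.2.1).
\item[(EG2)] Over a finite type $\cO/\varpi^a$-algebra, the Herr complex
of a projective \'etale $(\varphi,\Gamma)$-module is represented by a
complex $C^0\to C^1\to C^2$ of finite projective modules, compatibly with
finite type base change (Theorem 5.1.22).
\item[(EG3)] For each Hodge type and inertial type there is a closed
substack of $\cX_n$ which is a flat $p$-adic formal algebraic stack of
finite type, and whose points in finite flat $\cO$-algebras are the
potentially crystalline representations of these types. The same holds
for potentially semistable representations (Theorem 4.8.12).
\end{itemize}

Let $H$ be a standard parabolic, or its quotient by a smooth normal
subgroup of $U$. An object of $\cX_H$ is an exact tensor functor from
representations of $H$ on finite free $\cO$-modules to projective \'etale
$(\varphi,\Gamma)$-modules, together with an identification of its
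restriction to $\Gal(E/F)$ with the tautological functor. Equivalently,
it is an $H$-torsor with $(\varphi,\Gamma)$-structure and such an
identification.

For a local $\cO$-algebra $A$ of finite cardinality, Fontaine's
equivalence and Lang's theorem identify $\cX_H(A)$ with the groupoid of
parameters in $H(A)$ modulo $H^\circ(A)$. In particular, the framed
deformation ring $R_H$ of a point $\bar\rho$ is versal. If $\cY$ is a
closed substack, write $R_\cY$ for the corresponding quotient of $R_H$.
The map from its formal spectrum to the completion of $\cY$ is a torsor
under the formal group of $H$. So, when $\cY$ is algebraic of finite type
over $\F$,
\begin{equation}\label{eq:versal}
\dim R_\cY=\dim_{\bar\rho}\cY+\dim H.
\end{equation}

Representability theorems for these stacks are proved in
\cite{Lin23c,Min24}. We include an argument for the form that we need.

\begin{lem}\label{lem:rep}
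For a closed embedding $M\subset\GL_n$, the morphisms $\cX_M\to\cX_n$ and
$\cX_P\to\cX_M$ are representable by algebraic stacks of finite type. In
particular, $\cX_{P,\red}$ is an algebraic stack of finite type over
$\F$.
\end{lem}

\begin{proof}
The quotient $Y=(\GL_n\times\Gal(E/F))/M\cong\GL_n/M^\circ$ is affine,
since $M^\circ$ is reductive \cite[\S9]{Al14}. So it is the zero scheme
of an equivariant polynomial map $V\to V'$ between representations of
$\GL_n\times\Gal(E/F)$. Let $D\in\cX_n(A)$, with $A$ of finite type over
$\cO/\varpi^a$. Twisting by $D$ and by the tautological
$\Gal(E/F)$-torsor gives $Y_D$, $V_D$ and $V'_D$. The fiber of $\cX_M$
over $D$ is the functor of $(\varphi,\Gamma)$-invariant sections of
$Y_D$. This is the fiber over $0$ of $H^0(V_D)\to H^0(V'_D)$. By (EG2),
both functors $H^0$ are kernels of maps of vector bundles on $\Spec A$.
Hence the fiber is an affine scheme of finite type.

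For the second morphism, filter $U$ by normal subgroups $U_i$ of $P$ such
that each $V=U_i/U_{i+1}$ is a vector group on which $P$ acts linearly
through $M$. Let $D\in\cX_{P/U_i}(A)$. Its underlying torsor lives on an
affine scheme. So the torsor lifts to $P/U_{i+1}$, and so do the actions
of $\varphi$ and of a topological generator $\gamma$ of $\Gamma$. The
commutator of the two lifts is a Herr $2$-cochain $o$ of $V_D$.

After any base change, the groupoid of lifts of $D$ is that of the Herr
$1$-cochains with differential $o$, modulo $0$-cochains. Continuity of
the $\Gamma$-action is automatic: it amounts to topological nilpotence of
$\gamma-1$ modulo $\varpi$ \cite[Appendix D]{EG23}, which passes to
extensions. By (EG2), the stack of lifts has the form
$[\{c\in C^1:dc=o\}/C^0]$. It is algebraic of finite type. The last
assertion follows from (EG1).
\end{proof}

\begin{prop}\label{prop:dim}
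We have $\dim\cX_{P,\red}\le d\nu$. An open substack of $\cX_{P,\red}$
with no Borel-valued $\bFp$-point has dimension less than $d\nu$.
\end{prop}

\begin{proof}
Let $\cU$ be a non-empty open substack of dimension $m$. After enlarging
$\F$, choose a smooth morphism $S\to\cU$ of relative dimension $n$, with
$S$ a geometrically irreducible affine variety of dimension $m+n$. Then
\[
\#S(\F_q)=\sum_{x\in\cU(\F_q)/\cong}\frac{\#S_x(\F_q)}{|\Aut(x)|}.
\]
The fibers $S_x$ with a rational point are fibers of $S\times_\cU S\to S$,
so they have $O(q^n)$ points. By the Lang--Weil estimate,
$\sum_x|\Aut(x)|^{-1}\ge cq^m$ for some $c>0$ and all large $q$. This sum
is $|\sP|^{-1}$ times the number of parameters in $P(\F_q)$ that lie in
$\cU$. Now apply Theorem \ref{thm:count}.
\end{proof}

\section{Lifting along a parabolic}

A \emph{type} consists of a Hodge type $\mu$, a finite extension $L/E$,
and one of the words ``crystalline'' and ``semistable''. A parameter over
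$\bZp$ has this type if its Hodge type is $\mu$ and it is crystalline,
respectively semistable, over $L$. Put
\[
m(\mu)=\frac1{[E:F]}\,
\#\{(\kappa,\alpha):\alpha\in\Phi^+,\ \langle\alpha,\mu_\kappa\rangle>0\}.
\]
Then $m(\mu)\le d\nu$, with equality exactly when $\mu$ is regular. For
tame $L$-groups, stacks like those of the next lemma were constructed in
\cite{Lin23d}.

\begin{lem}\label{lem:closed}
For each type there is a closed substack $\cZ\subset\cX_G$, which is a
flat $p$-adic formal algebraic stack of finite type, whose $\bZp$-points
are the parameters of that type. Its $\bFp$-points are exactly their
reductions. For a crystalline type, each ring $R_\cZ$ is equidimensional
of dimension $1+\dim G+m(\mu)$.
\end{lem}

\begin{proof}
Embed $G$ in $\GL_n$. The parameters of the given type yield finitely
many Hodge and inertial types for $\GL_n$. Let $\cY\subset\cX_G$ be the
preimage of the union of the corresponding substacks in (EG3). By Lemma
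\ref{lem:rep}, it is a $p$-adic formal algebraic stack of finite type.

Restriction to $L$ \cite[\S3.7]{EG23} turns an object of $\cX_G$ into a
$(\varphi,\Gamma)$-module for $L$ with $G^\circ$-structure. So each
representation $V$ of $G^\circ$ gives a morphism from $\cX_G$ to an
Emerton--Gee stack for $L$. Intersect $\cY$ with the preimages of the
crystalline (respectively semistable) substacks of Hodge type
$V\circ\mu$, for all $V$. Let $\cZ$ be the closed substack of this
intersection cut out by the $\varpi$-power torsion. A conjugacy class of
cocharacters of $G^\circ$ is determined by its weights in all $V$, so
$\cZ$ has the required $\bZp$-points.

At an $\bFp$-point of $\cZ$, the ring $R_\cZ$ is non-zero and $\cO$-flat,
so it has a $\bZp$-point. In the crystalline case, the space underlying
$\Spec R_\cZ[1/p]$ is a union of connected components of framed
potentially crystalline deformation spaces. These are equidimensional of
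dimension $\dim G+m(\mu)$, for possibly disconnected $G$, by
\cite[Theorem A and \S3.3]{BG19}. (The smoothness of the center over
$\cO$, assumed there in order to define unframed rings, plays no role in
this statement about framed generic fibers.)
\end{proof}

\begin{thm}\label{thm:parabolic}
Let $\bar\rho:\Gal_F\to P(\bFp)$ be a parameter. Suppose that its
projection to $M$ has a potentially crystalline lift $r$ whose Hodge type
is regular for $M$. Let $\cZ\subset\cX_M$ belong to a crystalline type of
$r$, and let $\Spec R_0$ be an irreducible component of $\Spec R_\cZ$
containing $r$. Then:
\begin{enumerate}
\item $\cX_{P,\red}$ has dimension $d\nu$ at $\bar\rho$;
\item $\bar\rho$ has a lift to $P(\bZp)$ whose projection to $M$ lies on
$\Spec R_0$.
\end{enumerate}
\end{thm}

\begin{proof}
The morphism $P\to M$ is smooth with kernel $U$. By obstruction theory,
$R_P$ is a quotient of a power series ring over $R_M$ in
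$\dim Z^1(\Lie U)$ variables by $\dim H^2(\Lie U)$ relations. The
difference of these two numbers is $(d+1)\dim U$. Put
$R=R_P\widehat\otimes_{R_M}R_0$. By Lemma \ref{lem:closed} for $M$,
\[
\dim R\ge1+\dim M+d\ell+(d+1)\dim U=1+\dim P+d\nu.
\]
Let $\cY\subset\cX_P$ be the preimage of the special fiber of $\cZ$. It
is algebraic of finite type by Lemma \ref{lem:rep}, and $R/\varpi$ is a
quotient of $R_\cY$. By \eqref{eq:versal} and Proposition \ref{prop:dim},
\[
\dim R-1\le\dim R/\varpi\le\dim P+\dim_{\bar\rho}\cX_{P,\red}
\le\dim P+d\nu.
\]
So all these inequalities are equalities, which proves (1). Moreover
$\dim R>\dim R/\varpi$. Hence $R[1/p]\ne0$, and a closed point of its
spectrum gives (2).
\end{proof}

\part*{Part III: The construction of lifts}

\section{Tori and the density of Borel-valued points}

We regard characters of $\Gal_E$ as characters of $E^\times$, normalized
so that $\epsilon$ is the norm to $\Q_p$ on $\cO_E^\times$. A character
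$\psi:\Gal_E\to T(\bZp)$ is crystalline with Hodge--Tate cocharacters
$(\lambda_\kappa)$ exactly when it equals
$\prod_\kappa\lambda_\kappa\circ\kappa$ on $\cO_E^\times$. Put
\[
(\Nm\psi)(x)=\prod_{\sigma\in\Gal(E/F)}\sigma(\psi(\sigma^{-1}x)).
\]
For such $\psi$, the character $\Nm\psi$ is crystalline with cocharacters
\begin{equation}\label{eq:norm}
\mu_\kappa=\sum_\sigma\sigma\lambda_{\kappa\sigma}.
\end{equation}

\begin{lem}\label{lem:torus}
Suppose that $G^\circ=T$.
\begin{enumerate}
\item There is a parameter $\Gal_F\to G(\bZp)$ with finite image.
\item Let $\theta_0$ be a parameter over $\bZp$ and $\bar\theta$ a
parameter over $\bFp$. There is a character $\bar\psi:\Gal_E\to T(\bFp)$
such that, for every lift $\psi$ of $\bar\psi$, some lift $\theta$ of
$\bar\theta$ equals $\Nm\psi\cdot\theta_0$ on $\Gal_E$.
\item For any Hodge type $\mu$, we can choose $\psi$ in {\rm(2)} so that
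$\Nm\psi$ is the product of a crystalline character of Hodge type $\mu$
and the Teichm\"uller lift of a mod $p$ character.
\end{enumerate}
\end{lem}

\begin{proof}
Let $X$ be a lattice with an action of $\Gal(E/F)$. For every prime $l$,
the group $H^2(X\otimes\Q_l/\Z_l)$ is dual to
$H^0(X^\vee\otimes\Z_l(1))=0$. Hence $H^2$ vanishes on the discrete
modules $X\otimes\bFp^\times$ and $X\otimes\bZp^\times$, the latter being
uniquely divisible modulo torsion. The obstruction to (1) lies in
$H^2(T(\bZp))$, so it is zero.

The kernel of the sum map
$\operatorname{Ind}_{\Gal_E}^{\Gal_F}X_*(T)\to X_*(T)$ is a lattice. So
the same vanishing, with Shapiro's lemma, shows that corestriction
\[
H^1(\Gal_E,T(\bFp))\to H^1(\Gal_F,T(\bFp))
\]
is surjective. Choose $\bar\psi$ mapping to the class of the cocycle
$\bar\theta\bar\theta_0^{-1}$. Coboundaries lift, so the corestriction of
$\psi$ is represented by a continuous cocycle $c$ lifting
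$\bar\theta\bar\theta_0^{-1}$. Its restriction to $\Gal_E$ is $\Nm\psi$.
Then $\theta=c\,\theta_0$ proves (2).

For (3), put $\lambda_\kappa=\mu_\kappa$ for one $\kappa$ above each
embedding of $F$, and $\lambda_\kappa=0$ for the others. Take a
crystalline character with these cocharacters, and correct its reduction
by a Teichm\"uller lift.
\end{proof}

For connected groups and for tame $L$-groups, the structure of
irreducible parameters is described in \cite{Lin22,Lin23a}. The following
argument also allows wild ramification.

\begin{lem}\label{lem:irred}
An irreducible parameter $\bar r:\Gal_F\to M(\bFp)$ normalizes a maximal
torus of $M^\circ$. It has a potentially crystalline lift of regular
Hodge type.
\end{lem}

\begin{proof}
By the Borel--Tits theorem \cite{BT71}, $\bar r$ normalizes no
non-trivial connected unipotent subgroup of $M^\circ$. We also use two
results from \cite[7.2, 10.12]{St68}. An automorphism of a connected
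linear algebraic group stabilizes a Borel subgroup; and if it has only
finitely many fixed points, then the group is solvable. All centralizers
below are given their reduced structure.

Let $S$ be the connected centralizer of $\bar r(I_F)$ in $M^\circ$. The
Galois group acts on $S$ through a cyclic quotient, so it stabilizes a
Borel subgroup of $S$. The unipotent radical of this Borel subgroup must
be trivial. Thus $S$ is a torus.

Let $D$ be the derived group of the Levi subgroup $C_{M^\circ}(S)$. Since
$S\cap D$ is finite, $I_F$ has finitely many fixed points on $D$. Suppose
that $D\ne1$. By (a) and (b), the connected centralizer $D_1$ of
$\bar r(I_F^+)$ in $D$ is not a torus. Its unipotent radical is
normalized by $\bar r$, hence trivial. So $D_1$ is not solvable. But
$I_F$ acts on $D_1$ through a cyclic quotient, with finitely many fixed
points. This is a contradiction. Hence $C_{M^\circ}(S)$ is a maximal
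torus normalized by $\bar r$.

After conjugation this torus is $T$. Apply Lemma \ref{lem:torus} to the
union of the components of $N_M(T)$ that meet the image of $\bar r$, with
$\theta_0$ of finite image. Its component group preserves the set of
roots of $M^\circ$, so we can choose every $\mu_\kappa$ regular for
$M^\circ$. The resulting lift is a crystalline $T$-valued character on an
open subgroup.
\end{proof}

\begin{cor}\label{cor:dense}
Fix finitely many types. If every parameter in $B(\bFp)$ has a lift to
$G(\bZp)$ of one of these types, then so does every parameter in
$G(\bFp)$.
\end{cor}

\begin{proof}
Let $\cY\subset\cX_G$ be the union of the corresponding closed substacks
of Lemma \ref{lem:closed}, and suppose that $\bar\rho\notin\cY$. After
conjugation, $\bar\rho$ takes values in a standard parabolic $P$ and has
irreducible projection to $M$. Let $\cU\subset\cX_{P,\red}$ be the
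complement of the preimage of $\cY$. It is open and contains $\bar\rho$.
So its dimension is $d\nu$, by Lemma \ref{lem:irred} and Theorem
\ref{thm:parabolic}(1). But $\cU$ has no Borel-valued point, which
contradicts Proposition \ref{prop:dim}.
\end{proof}

\section{The existence of lifts of small or prescribed Hodge type}
\label{sec:lifts}

\begin{prop}\label{prop:borel}
Let $\bar\rho:\Gal_F\to B(\bFp)$ be a parameter, and let $\theta$ lift
its projection to $\wT$. Suppose that $\theta$ is crystalline over
$L\supset E$, and that its Hodge--Tate cocharacters form a regular Hodge
type $\mu$ for $G$. Then $\bar\rho$ has a lift to $B(\bZp)$ of Hodge type
$\mu$ that is semistable over $L$. If
\begin{equation}\label{eq:noncyc}
(\alpha\circ\theta)|_{I_E}\ne\epsilon|_{I_E}
\qquad\text{for all }\alpha\in\Delta,
\end{equation}
then this lift is crystalline over $L$.
\end{prop}

\begin{proof}
Theorem \ref{thm:parabolic} gives a lift $\rho$ whose projection
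$\theta'$ to $\wT$ lies on the same component as $\theta$. All points of
this component agree on $I_L$. So they have only finitely many
restrictions to $I_E$, and by irreducibility $\theta'=\theta$ on $I_E$.
We may therefore assume $\theta'=\theta$. The rest is the usual argument
for ordinary representations (cf.\ \cite[Lemma 3.1.4]{GG12}).

Restrict to $\Gal_E$. For $\alpha\in\Phi^+$, the character
$\alpha\circ\theta$ has positive Hodge--Tate weights. Hence
$H^1(\Gal_E,(\alpha\circ\theta)\otimes_{\Q_p}B_\dR^+)=0$ by Tate's
theorem. By induction along a central filtration of $U$ by root groups,
$\rho$ is conjugate to $\theta$, as a semilinear action, by an element of
$U(\cO\otimes_{\Z_p}B_\dR^+)$. So $\rho$ is de Rham of Hodge type $\mu$,
and therefore potentially semistable \cite{Be02}. In any representation
of $B^\circ$, the group $I_L$ acts on $D_{\mathrm{pst}}$ unipotently and
through a finite quotient, hence trivially. Thus $\rho$ is semistable
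over $L$.

The monodromy operator is a tensor derivation which vanishes on
representations of $T$. It commutes with the Galois action and satisfies
$N\varphi=p\varphi N$. So it is an element of
$D_{\st,E}(\Lie U)^{\varphi=1/p}$. If it is non-zero, then
$D_{\st,E}((\alpha\circ\theta)\epsilon^{-1})^{\varphi=1}\ne0$ for some
$\alpha\in\Phi^+$. The character $(\alpha\circ\theta)\epsilon^{-1}$ is
then crystalline of slope $0$. Its weights
$\langle\alpha,\mu_\kappa\rangle-1$ are non-negative and, by weak
admissibility, add up to $0$. So $\alpha$ is simple and the character is
unramified, contrary to \eqref{eq:noncyc}.
\end{proof}

Condition \eqref{eq:noncyc} holds for $\alpha$ as soon as some
$\langle\alpha,\mu_\kappa\rangle\ge2$. Under (S) there is a parameter
$\theta_0:\Gal_F\to\wT(\cO)$ that is trivial on $I_E$: either send
Frobenius to any point of the appropriate component, or use the given
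splitting. Let $\xi$ be the sum of the positive coroots. It is central in
$\wT$, and $\langle\alpha,\xi\rangle=2$ for $\alpha\in\Delta$.

\begin{thm}\label{thm:prescribed}
Assertions {\rm(1)} and {\rm(2)} of Theorem \ref{thm:B} hold. If
$\bar\rho$ takes values in $B$, the lifts can be chosen in $B$.
\end{thm}

\begin{proof}
By Corollary \ref{cor:dense} we may assume that $\bar\rho$ takes values
in $B$. Lift its projection to $\wT$ to a parameter $\theta$ as in Lemma
\ref{lem:torus}(3). Teichm\"uller lifts of characters of $\Gal_E$ become
unramified over $E_1$.

For (2), take $\theta_0$ trivial on $I_E$. Then $\theta$ is crystalline
over $E_1$, and Proposition \ref{prop:borel} applies.

For (1), take $\theta_0$ with finite image, and put
$m=(q_E-1)|\theta_0(\Gal_F)|$. Using the cyclotomic $\Z_p$-extension,
choose a character $\eta:\Gal_F\to\bZp^\times$ of $p$-power order such
that $\eta^{2m}$ is non-trivial on $I_E$. Replace $\theta$ by
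$(\xi\circ\eta)\theta$, which has the same reduction. For
$\alpha\in\Delta$, the character $\alpha\circ\theta$ of $\Gal_E$ is now a
crystalline character times a ramified character of finite order. So
\eqref{eq:noncyc} holds. Let $L/E_1$ be a finite extension over which
$\theta_0$ and $\eta$ are trivial. It depends on neither $\mu$ nor
$\bar\rho$, and Proposition \ref{prop:borel} gives the lift.
\end{proof}

\begin{cor}\label{cor:final}
Each $\cX_{P,\red}$ is equidimensional of dimension $d\nu$, and the
Borel-valued points are dense in it. If $\mu$ is not regular and $L/E$ is
finite, some parameter in $G(\bFp)$ has no lift of Hodge type $\mu$ that
is crystalline over $L$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:prescribed} for $M$, Theorem \ref{thm:parabolic}(1)
applies at every $\bFp$-point of $\cX_{P,\red}$. This gives
equidimensionality, and density follows from Proposition \ref{prop:dim}.
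The stack $\cX_{G,\red}$ is non-empty by Lemma \ref{lem:torus}(1) for
$\wT$. For irregular $\mu$, Lemma \ref{lem:closed} and \eqref{eq:versal}
show that the liftable locus has dimension at most $m(\mu)<d\nu$.
\end{proof}

\begin{thm}\label{thm:small}
Assume {\rm(S)}. Every parameter $\bar\rho:\Gal_F\to G(\bFp)$ has a lift
that is crystalline over $E$ and satisfies \eqref{eq:range}. If
$\bar\rho$ takes values in $B$, the lift can be chosen in $B$.
\end{thm}

\begin{proof}
Suppose first that $\bar\rho$ takes values in $B$. Take $\theta_0$
trivial on $I_E$, and let $\bar\psi$ be given by Lemma \ref{lem:torus}(2)
for the projection of $\bar\rho$ to $\wT$. Choose cocharacters
$\lambda_\kappa$ such that
\begin{equation}\label{eq:congr}
\prod_\kappa\lambda_\kappa\circ\kappa\ \text{ reduces to }\ \bar\psi
\ \text{ on }\cO_E^\times.
\end{equation}
Define $\mu$ by \eqref{eq:norm} and put
$a(\kappa,\alpha)=\langle\alpha,\mu_\kappa\rangle$ for $\alpha\in\Delta$.
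This function is constant on the orbits of the free action
$(\kappa,\alpha)\mapsto(\kappa\sigma^{-1},\sigma\alpha)$ of $\Gal(E/F)$.
Adding a large multiple of $(q_E-1)\xi$ to each $\lambda_\kappa$, we may
assume that $a\ge2$ everywhere.

Choose $\omega_\alpha\in X_*(T)$ with
$\langle\beta,\omega_\alpha\rangle=z\delta_{\alpha\beta}$ for
$\alpha,\beta\in\Delta$. Adding $\omega_\alpha$ to $\lambda_\kappa$
increases $a$ by $z$ on the orbit of $(\kappa,\alpha)$ and changes no
other value. Write $\bar\kappa$ for the embedding of the residue field of
$E$ induced by $\kappa$. Every embedding of this residue field is induced
by some $\kappa'$ above $J$. The following two moves preserve
\eqref{eq:congr}.
\begin{itemize}
\item If $\kappa|_F\notin J$ and $a(\kappa,\alpha)>z$, subtract
$\omega_\alpha$ from $\lambda_\kappa$ and add it to $\lambda_{\kappa'}$,
where $\kappa'|_F\in J$ and $\bar\kappa'=\bar\kappa$.
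\item If $\kappa|_F\in J$ and $a(\kappa,\alpha)>zp$, subtract
$p\omega_\alpha$ from $\lambda_\kappa$ and add $\omega_\alpha$ to
$\lambda_{\kappa'}$, where $\kappa'|_F\in J$ and
$\bar\kappa'=\bar\kappa^p$.
\end{itemize}
Each move keeps $a\ge1$ and leaves $a(\kappa',\alpha)\ge2$. So it
preserves the property that, for each simple root $\beta$, some
$a(\cdot,\beta)$ is at least $2$. The first move decreases the sum of the
values of $a$ outside $J$. The second leaves that sum unchanged and
decreases the total sum. So the process stops, and then \eqref{eq:range}
holds.

By \eqref{eq:congr}, $\bar\psi$ has a crystalline lift $\psi$ with
cocharacters $(\lambda_\kappa)$. The corresponding $\theta$ is
crystalline over $E$, has cocharacters $\mu$, and satisfies
\eqref{eq:noncyc}. Proposition \ref{prop:borel} with $L=E$ gives the
required lift.

The Hodge type that we used depends only on $\bar\psi|_{I_E}$, for which
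there are finitely many possibilities. Corollary \ref{cor:dense} now
gives the theorem for all $\bar\rho$.
\end{proof}

\end{document}
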